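\documentclass[12pt, reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[top=1in, bottom=1in, left=1.2in, right=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\e}{\mathfrak{e}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\spn}{\mathrm{spn}}
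\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Av}{Av}

\begin{document}

\title[Higher Green functions on hyperbolic $3$-space and abelian integrals]{Higher Green functions on hyperbolic $3$-space, abelian integrals, and mock modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the arithmetic nature of higher Green functions on Lorentzian lattices of signature $(1,3)$ at individual special points. Each value is a linear combination of logarithms of algebraic numbers plus a period of a differential of the third kind on modular curves. It is a combination of logarithms alone if and only if it equals its own average over a spinor genus. Consequently, the analogue of the Gross--Zagier conjecture fails at almost all special points of hyperbolic $3$-space. As a further application of the method, we prove the conjecture of Bruinier and Ono that a mock modular form of weight $\frac12$ on $\Gamma_0(M)$ has transcendental coefficients unless its shadow is a combination of unary theta functions.
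\end{abstract}

\maketitle

\section{Introduction}

Regularised theta lifts have become a standard source of algebraicity theorems. The best known example is the conjecture of Gross and Zagier \cite{GZ}, which predicts that suitable combinations of higher Green functions on modular curves take logarithms of algebraic numbers as their values at CM points. Gross, Kohnen, and Zagier \cite{GKZ} proved it after averaging in both variables. Bruinier, Ehlen, and Yang \cite{BEY} removed one of the averages by means of a higher Siegel theta lift, and the conjecture was settled by Li \cite{Li} and Bruinier, Li, and Yang \cite{BLY}.

The same lifts exist on real hyperbolic space. Bruinier and Schwagenscheidt \cite{BS} and Males \cite{Mal} evaluated Siegel theta lifts on Lorentzian lattices at special points, and Males deduced vector-valued versions of Mertens' Eichler--Selberg type relations \cite{Mer}. These lifts are singular along hyperplanes, and their evaluation only requires mock modular forms with unary shadows. The lifts which are singular at points, that is, the Green functions, are harder. Herrero, Imamo\=glu, von Pippich, and Schwagenscheidt \cite{HIPS} proved that on Bianchi manifolds of prime discriminant their double averages, with or without a twist, are combinations of logarithms and $\pi$. They suggested that the Gross--Zagier conjecture might fail for individual values. They also explained why they could not fix either variable: this needs the coefficients of mock modular forms of weight $\frac12$ whose shadows are ternary theta functions.

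In the present paper we determine the values at individual points. Let $(L,Q)$ be any even lattice of signature $(1,3)$. The Grassmannian $\Gr(L)$ of positive lines in $L\otimes\R$ is hyperbolic $3$-space, and its rational lines are called special points. Fix a component $\mathcal{C}$ of the cone $Q>0$. Let $s\geq 2$ be an integer, and let $f\in M^!_{1-s,L^-}$ be a weakly holomorphic modular form with algebraic coefficients $c_f(\mu,n)$ (see Section \ref{Sec: prelims} for notation). Its higher Green function is
\begin{align}\label{Eqn: Green}
G_f(z)\coloneqq \pi\sum_{\substack{X\in L'\cap\mathcal{C}\\ X\notin z}} c_f(X,-Q(X))\,Q(X)^{\frac{s-1}{2}}\,\varphi_s\big(\cosh d(z,\R X)\big),
\end{align}
where $d$ is the hyperbolic distance and $\varphi_s(t)\coloneqq (t+\sqrt{t^2-1})^{-s}(t^2-1)^{-\frac12}$. Omitting the terms with $X\in z$ gives $G_f$ a value at its singularities too. The function $G_f$ is invariant under the group $\Gamma$ of elements of $\Spin(L\otimes\Q)$ which preserve every coset in $L'/L$.

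A special point $w$ has a spinor genus, which is a finite set of special points in $\Gamma\backslash\Gr(L)$ with a natural probability measure (see Section \ref{Sec: special}). Write $G_f^{\spn}(w)$ for the average of $G_f$ over this set. Let $\cL\subset\C$ be the $\Qb$-span of $1$ and all logarithms of non-zero algebraic numbers, so that $\pi\in\cL$. Let $\cP$ be the $\Qb$-span of the periods $\int_C\eta$, where $C$ is a closed cycle on a modular curve and $\eta$ is a differential over $\Qb$ with at most simple poles, all at cusps and CM points.

\begin{theorem}\label{Thm: main}
For every special point $w$ the following are true.
\begin{enumerate}
\item We have $G_f^{\spn}(w)\in\cL$.
\item We have $G_f(w)-G_f^{\spn}(w)\in\cP$.
\item We have $G_f(w)\in\cL$ if and only if $G_f(w)=G_f^{\spn}(w)$.
\end{enumerate}
\end{theorem}

\begin{remarks}\leavevmode
\begin{enumerate}
\item The lattice may be anisotropic, so compact manifolds are included. The proof also shows that a $\Qb$-linear combination of differences $G_f(w)-G^{\spn}_f(w)$, with $L$, $s$, $f$ and $w$ all varying, is either zero or outside $\cL$.
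\item As in \cite{BEY}, the singularities of $G_f$ run over all vectors of given norm in a coset. Both points are individual when these vectors form one orbit, as in the example below. We make no claim about two arbitrary individual points.
\end{enumerate}
\end{remarks}

Part (3) turns a question of transcendence into the question of whether two numbers are equal. It follows that logarithmic values are rare.

\begin{theorem}\label{Thm: failure}\leavevmode
\begin{enumerate}
\item Let $s$ be even. Modulo $\Gamma$, there are only finitely many special points $w$ such that $G_f(w)\in\cL$ for all $f\in M^!_{1-s,L^-}$ with algebraic coefficients.
\item Let $s\geq2$ and $G_f\neq0$. Along any sequence of $\Gamma$-inequivalent special points, the proportion of the spinor genus on which $G_f$ takes a value in $\cL$ tends to $0$.
\end{enumerate}
\end{theorem}

Both theorems rest on a result about regularised Petersson inner products. Let $\cM^!$ and $\cS$ be the spaces of weakly holomorphic forms and cusp forms of weight $\frac32$ of all congruence levels. Let $\cU\subset\cS$ be the span of the unary theta functions, and $\cU^\perp$ its orthogonal complement in $\cS$.

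\begin{theorem}\label{Thm: periods}
Let $h_1,\dots,h_k\in\cM^!$ and $g_1,\dots,g_k\in\cS$ have algebraic coefficients, and put $\Omega\coloneqq\pi\sum_i(h_i,g_i)$. Then $\Omega\in\cP$. If all $g_i$ lie in $\cU$, then $\Omega\in\Qb\pi$. If all $g_i$ lie in $\cU^\perp$ and $\Omega\in\cL$, then $\Omega=0$.
\end{theorem}

To prove this we write every cusp form in terms of cycle integrals of the Kudla--Millson theta function \cite{KM}, so that $(h,g)$ becomes a period of Borcherds' Shimura lift of $h$. We then apply W\"ustholz's analytic subgroup theorem. The closest earlier result is due to Bruinier \cite{BruP}, who expressed the coefficients of certain weight $\frac12$ harmonic Maass forms attached to newforms as quotients of a period of the third kind by one of the first kind. Inner products of weight $\frac32$ were related to other cycle integrals by Duke, Imamo\=glu, and T\'oth \cite{DIT}.

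As a further application we consider a conjecture from the introduction of Bruinier and Ono's paper \cite{BO} (see also \cite{ELS}). It states that a harmonic Maass form of weight $\frac12$ on $\Gamma_0(M)$ with algebraic principal parts has a transcendental coefficient unless its shadow lies in $\cU$. Their results give this for particular forms attached to newforms. We prove it in general, in a stronger form, by reducing to their criterion in terms of Heegner divisors.

\begin{theorem}\label{Thm: BO}
Let $F$ be a harmonic Maass form of weight $\frac12$ on $\Gamma_0(M)$, where $4\mid M$, with any Dirichlet character and with cuspidal shadow $\xi_{1/2}F$. The coefficients $c_F^+(n)$ at $\infty$ span a finite-dimensional $\Qb$-vector space if and only if $\xi_{1/2}F\in\cU$.
\end{theorem}

We close the introduction with an example. Let $L$ be the lattice of binary Hermitian matrices over $\Z[i]$ with $Q=\det$. By \cite[Example 1.3]{HIPS} there is a form $f=q^{-1}\e_0+O(1)$ of weight $-1$, and $4G_f$ is the Green function $G_2(\mathrm{j},\cdot)$ of $\mathrm{PSL}_2(\Z[i])$, where $\mathrm{j}$ is the standard base point of the upper half-space. It is shown in \cite{HIPS} that
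\begin{align*}
G_2(\mathrm{j},2\mathrm{j})=16L(\chi_{12},1)-4L(\chi_{28},1)+28L(\chi_{60},1)-2\pi\in\cL .
\end{align*}
In contrast, we show in Section \ref{Sec: failure} that
\begin{align}\label{Eqn: example}
G_2(\mathrm{j},\sqrt{m}\,\mathrm{j})\notin\cL\qquad\text{for all sufficiently large integers } m.
\end{align}

\subsection*{Outline}
Section \ref{Sec: prelims} contains background and two lemmas. In Section \ref{Sec: lift} we study the Kudla--Millson lift of weakly holomorphic forms and prove Theorem \ref{Thm: periods}. Theorems \ref{Thm: main} and \ref{Thm: failure} are proved in Section \ref{Sec: values}, and Theorem \ref{Thm: BO} in Section \ref{Sec: mock}.

\section{Preliminaries}\label{Sec: prelims}

Throughout, $\tau=u+iv\in\HH$, $e(x)\coloneqq e^{2\pi ix}$, $q\coloneqq e(\tau)$ and $D\coloneqq\frac{1}{2\pi i}\frac{\partial}{\partial\tau}$. We write $d\mu=v^{-2}\,du\,dv$, and $\cF_T$ for the standard fundamental domain of $\SL_2(\Z)$ cut off at height $T$. A modular form is called algebraic if its Fourier coefficients are.

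\subsection{The Weil representation}
Let $\widetilde\Gamma\coloneqq\Mp_2(\Z)$, with standard generators $\widetilde S$ and $\widetilde T$, and let $\widetilde\Gamma_\infty\coloneqq\langle\widetilde T\rangle$. For an even lattice $K$, let $\rho_K$ be the Weil representation on $\C[K'/K]$, with basis $\e_\mu$ and standard bilinear pairing $\langle\cdot,\cdot\rangle$. We write $K^-$ for $K$ with the negated form, $|_{\kappa,K}$ for the slash operator, and $M^!_{\kappa,K}$ for the weakly holomorphic forms. This space has a basis with rational coefficients \cite{McG}. If $K$ is positive definite, then $\Theta_K$ is its vector-valued theta function.

We use Serre duality in the following form \cite{Bor2}. A formal $\widetilde T$-invariant Laurent series $B$ with values in $\C[K'/K]$ lies in $M^!_{\kappa,K}$ if and only if the constant term $\CT\langle f,B\rangle$ vanishes for all $f\in M^!_{2-\kappa,K^-}$.

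\subsection{Inner products and harmonic Maass forms}
The spaces $\cM^!$ and $\cS$ are unions, over $4\mid M$, of spaces of forms on $\Gamma(M)$ with the theta multiplier. They contain the components of vector-valued forms of weight $\frac32$. They are spanned by their algebraic elements, and these are stable under $\widetilde\Gamma$ and under $\tau\mapsto t\tau+x$ for rational $t>0$ and $x$. The space $\cU$ is spanned by the series $\sum_{b\in\Q}b\,\psi(b)q^{tb^2}$, where $t\in\Q_{>0}$ and $\psi$ is a periodic function supported on a lattice. It is stable under the same operations.

Let $\Av_\gamma$ denote the mean over $\gamma\in\widetilde\Gamma$ modulo a sufficiently small subgroup of finite index. For $h\in\cM^!$ and $g\in\cS$ put
\begin{align*}
(h,g)\coloneqq\lim_{T\to\infty}\int_{\cF_T}\Av_\gamma\Big((h|\gamma)\,\overline{(g|\gamma)}\Big)v^{\frac32}\,d\mu .
\end{align*}
The limit is unchanged if different cusps are cut off at different heights. Hence
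\begin{align}\label{Eqn: dilation}
\big(h(\tau),g(t\tau)\big)=t^{-\frac32}\big(h(\tau/t),g(\tau)\big).
\end{align}
For $h,g\in M^!_{3/2,K}$ with $g$ holomorphic at $\infty$, we define $(h,g)$ by
\begin{align*}
\int_{\cF_T}\langle h,\overline g\rangle v^{\frac32}d\mu=c\sqrt T+(h,g)+o(1),
\end{align*}
with a constant $c$. If $g$ is a cusp form, then $c=0$ and $(h,g)=\sum_\nu(h_\nu,g_\nu)$.

A harmonic Maass form $F$ of weight $\frac12$ has a holomorphic part $F^+=\sum c_F^+(n)q^n$, a non-holomorphic part $F^-$, and a shadow $\xi_{1/2}F=2iv^{1/2}\,\overline{\partial F/\partial\overline\tau}$. Every cusp form of weight $\frac32$ is a shadow \cite[Theorem 3.7]{BF}. Stokes' theorem, as in \cite[Proposition 3.5]{BF}, gives
\begin{align}\label{Eqn: Stokes}
(h,\xi_{1/2}F)=\Av_\gamma\CT\big((h|\gamma)(F|\gamma)^+\big),\qquad (h,\xi_{1/2}F)=\CT\langle h,F^+\rangle
\end{align}
in the scalar-valued and vector-valued cases respectively.

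\subsection{Special points and theta functions}\label{Sec: special}
For a special point $w$ let $P\coloneqq L\cap w$ and $N\coloneqq L\cap w^\perp$, so that $N^-$ is a positive definite ternary lattice. Let $\mathbf G\coloneqq\Spin(L\otimes\Q)$ and $\mathbf H\coloneqq\Spin(N\otimes\Q)$. Let $\mathbf K\subset\mathbf G(\A_f)$ be the stabiliser of all cosets in $L'/L$. By strong approximation each $k\in\mathbf H(\A_f)$ lies in $\gamma^{-1}\mathbf K$ for some $\gamma\in\mathbf G(\Q)$, and we put $w_k\coloneqq\gamma w\in\Gamma\backslash\Gr(L)$. These points form the \emph{spinor genus} of $w$. Its measure is the image of the invariant probability measure on $\mathbf H(\Q)\backslash\mathbf H(\A_f)$.

Let $\Theta_k$ be the vector-valued theta function whose $\nu$-th component belongs to the coset $k(\nu+N^-)$. Let $E$ be its average over the adelic orthogonal group of $N$, and let $E+\vartheta$ be its average over $\mathbf H(\Q)\backslash\mathbf H(\A_f)$. This gives a decomposition
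\begin{align}\label{Eqn: decomposition}
\Theta_{N^-}=E+\vartheta+g
\end{align}
into forms with rational coefficients. By the Siegel--Weil formula $E$ is the Eisenstein series. The components of $\vartheta$ lie in $\cU$, since $\vartheta$ is a sum of theta lifts of non-trivial characters \cite{Sni}. Those of $g$ lie in $\cU^\perp$, since $g$ is a sum of theta lifts of infinite-dimensional representations \cite{Wal80,Wal91}. For lattices this decomposition is due to Schulze-Pillot \cite{SP}.

The Eisenstein part is treated by the computation of \cite[Section 3]{HIPS}, which we recall.

\begin{lemma}\label{Lemma: Eisenstein}
If $h\in M^!_{3/2,N^-}$ is algebraic, then $\pi(h,E)\in\cL$.
\end{lemma}

\begin{proof}
Let $\widetilde E(\tau,\sigma)\coloneqq\frac14\sum_{\gamma\in\widetilde\Gamma_\infty\backslash\widetilde\Gamma}(v^\sigma\e_0)|_{1/2,N}\gamma$. Apart from $v^\sigma\e_0$, its Fourier coefficient of index $(\nu,n)$ is a fixed algebraic number times
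\begin{align*}
Z(\nu,n;2\sigma-1)\,v^\sigma\int_\R(t+iv)^{-\frac12}|t+iv|^{-2\sigma}e(-nt)\,dt
\end{align*}
(see \cite[Section 3]{BK}). Here
\begin{align*}
Z(\nu,n;\epsilon)\coloneqq\sum_{c\geq1}c^{-3-\epsilon}\sum_{d\in(\Z/c\Z)^\times}\ \sum_{Y\in N/cN}e\Big(\frac{d\,(Q(Y+\nu)-n)}{c}\Big).
\end{align*}
The Euler factors of $Z$ lie in $\Q(p^{-\epsilon})$ and are regular at $\epsilon=0$, where they equal the local densities for representing $n$ by $\nu+N$. Almost all of them agree with those of $L(\chi,1+\epsilon)/\zeta(2+2\epsilon)$, where $\chi$ is the character of $\Q(\sqrt{2n|\det N|})$. For $n=0$ the numerator is $\zeta(1+2\epsilon)$ instead.

Choose a prime $p$ at which $N$ is anisotropic. If $n=0$ or $\chi$ is trivial, then the local density at $p$ vanishes and cancels the pole. Thus $\widetilde E$ is regular at $\sigma=\frac12$, and Dirichlet's class number formula gives $Z(\nu,n;0)\in\pi^{-2}\cL$ for all $n\geq0$. For $n\geq0$ and $\sigma=\frac12$ the remaining factor is $-2\pi i(-2i)^{-1/2}e^{-2\pi nv}$, by the residue theorem. So the holomorphic part of $\widetilde E(\tau,\frac12)$ has coefficients in $\pi^{-1}\cL$. Its shadow is $\frac12E$, and \eqref{Eqn: Stokes} finishes the proof.
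\end{proof}

\subsection{Rankin--Cohen brackets}\label{Sec: RC}
For $x\in w$ let $r(x)\coloneqq\pm\sqrt{Q(x)}$, with the positive sign on $\mathcal C$. Write $s=2j+\varepsilon$ with $\varepsilon\in\{0,1\}$. The series $\sum_{x\in P'}r(x)^\varepsilon q^{Q(x)}\e_x$ has weight $\frac12+\varepsilon$ for $\rho_P$. Its $j$-th Rankin--Cohen bracket with a function $A$ of weight $\kappa$ is $\sum_{x,i}a_i\,r(x)^{s-2i}q^{Q(x)}D^iA\otimes\e_x$, where
\begin{align*}
\frac{a_{i+1}}{a_i}=-\frac{(s-2i)(s-2i-1)}{4(i+1)(\kappa+i)}.
\end{align*}
For $\kappa=1-s$ and $\kappa=\frac12$ respectively, $\sum_ia_it^ir^{s-2i}$ is therefore a non-zero multiple of
\begin{align*}
p_s(t,r)&\coloneqq\big(r+\sqrt{r^2+t}\big)^s+\big(r-\sqrt{r^2+t}\big)^s=\sum_{i=0}^j\frac{s}{s-i}\binom{s-i}{i}t^i(2r)^{s-2i},\\
\widetilde p_s(t,r)&\coloneqq p_s(-t-r^2,r)=2\sum_{i=0}^j(-1)^i\binom{s}{2i}t^ir^{s-2i}.
\end{align*}
Combining these brackets with the restriction and trace maps for $P\oplus N\subset L$, we define
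\begin{align*}
H_s(f)_\nu&\coloneqq\sum_{\substack{x\in P'\\x+\nu\in L'}}q^{Q(x)}\,p_s(D,r(x))f_{x+\nu}&&(\nu\in N'/N),\\
B_s(F)_\mu&\coloneqq\sum_{\substack{x\in P',\ \nu\in N'/N\\x+\nu\in L+\mu}}q^{Q(x)}\,\widetilde p_s(D,r(x))F_\nu&&(\mu\in L'/L).
\end{align*}
On smooth functions, $H_s$ intertwines $|_{1-s,L^-}$ with $|_{3/2,N^-}$, and $B_s$ intertwines $|_{1/2,N}$ with $|_{1+s,L}$. On Laurent series the definition of $\widetilde p_s$ gives
\begin{align}\label{Eqn: adjoint}
\CT\langle H_s(f),F\rangle=\CT\langle f,B_s(F)\rangle.
\end{align}

\subsection{Abelian integrals}\label{Sec: abelian}
W\"ustholz's analytic subgroup theorem \cite{Wus} (see also \cite[Chapter 6]{HW}) is the following statement. Let $\mathbb G$ be a connected commutative algebraic group over $\Qb$, and $\ell$ a linear form on $\Lie\mathbb G$ defined over $\Qb$. If $c\in\Lie\mathbb G(\C)$ satisfies $\exp(c)\in\mathbb G(\Qb)$ and $\ell(c)=0$, then there is a connected algebraic subgroup $H$ over $\Qb$ with $c\in\Lie H(\C)\subset\ker\ell$.

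Let $A$ be a complex semiabelian variety with maximal torus $A_{\mathrm{tor}}$, and view $\mathfrak k\coloneqq H_1(A,\R)$ inside $\Lie A$. Then $\mathfrak k=H_1(A_{\mathrm{tor}},\R)\oplus(\mathfrak k\cap i\mathfrak k)$, because the two summands meet trivially and have complementary dimensions. Let $c\mapsto c^\flat$ be the projection to the second summand. It commutes with homomorphisms and with complex conjugation, and it is zero on tori.

Let $Y$ be a smooth curve over $\Qb$, possibly disconnected, and let $J_Y$ be its generalised Jacobian. Then $H_1(J_Y,\Z)=H_1(Y,\Z)$, and the invariant forms on $J_Y$ are the regular differentials on $Y$ with at most simple poles at the punctures. For a cycle $C$, the difference $C^\flat-C$ is a real combination of loops around punctures. We call a $1$-form \emph{admissible} if it equals $\eta_1+\overline{\eta_2}$, where $\eta_1,\eta_2$ are such differentials defined over $\Qb$. The second part of the next lemma is a variant of the theorem of Waldschmidt and Scholl \cite{Sch} used in \cite{BO}.

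\begin{lemma}\label{Lemma: transcendence}
Let $\alpha=\eta_1+\overline{\eta_2}$ be admissible.
\begin{enumerate}
\item If $C\in H_1(Y,\Z)$ and $\int_C\alpha\in\cL$, then $\int_{C^\flat}\alpha=0$.
\item If $\alpha$ is exact, then the residue divisor of $\eta_1$ is a $\Qb$-linear combination of principal divisors.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A\coloneqq J_Y\times\overline{J_Y}$, where the bar denotes the complex conjugate variety. The pair $\ell\coloneqq(\eta_1,\overline{\eta_2})$ is a linear form on $\Lie A$ over $\Qb$. A cycle $C$ gives a period $c\coloneqq(C,\overline C)$ of $A$ with $\ell(c)=\int_C\alpha$ and $\ell(c^\flat)=\int_{C^\flat}\alpha$.

(1) Suppose that $\ell(c)=\beta_0+\sum_{i=1}^k\beta_i\log\alpha_i$ with $\alpha_i,\beta_i\in\Qb$. Apply the analytic subgroup theorem to $A\times\mathbb G_a\times\mathbb G_m^k$, the vector $(c,1,\log\alpha_1,\dots,\log\alpha_k)$, and the form $(\ell,-\beta_0,\dots,-\beta_k)$. Let $H$ be the resulting subgroup, $H'$ its projection to $A$, and $H_0$ the identity component of $H\cap A$. Then $c\in H_1(H',\Z)$, and $\ell$ vanishes on $\Lie H_0$. The group $H/H_0$ is affine, so its semiabelian quotient $H'/H_0$ is a torus. Hence $c^\flat$ maps to zero in this quotient. So $c^\flat\in\Lie H_0$ and $\ell(c^\flat)=0$.

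(2) Apply the theorem to each element of a basis of $H_1(Y,\Z)$, and let $H\subset A$ be the sum of the subgroups obtained. The vectors $(C,\overline C)$ span the Lie algebra of the abelian quotient of $A$ over $\C$, so $A/H$ is a torus. Since $\ell$ comes from $A/H$, it is a $\Qb$-linear combination of differentials of characters. Restricting to $J_Y$, we see that $\eta_1$ is a combination of logarithmic derivatives of units on $Y$.
\end{proof}

\section{The Kudla--Millson lift of weakly holomorphic forms}\label{Sec: lift}

In this section $z=x+iy\in\HH$ is an auxiliary variable. For a rational binary quadratic form $\lambda=[a,b,c]$ put
\begin{align*}
\delta(\lambda)\coloneqq b^2-4ac,\qquad\lambda(z)\coloneqq az^2+bz+c,\qquad\lambda_z\coloneqq\frac{a|z|^2+bx+c}{y}.
\end{align*}
Then
\begin{align}\label{Eqn: lambda}
\delta(\lambda)+\lambda_z^2=\frac{|\lambda(z)|^2}{y^2},\qquad d\lambda_z=\frac{i}{2y^2}\big(\lambda(\overline z)\,dz-\lambda(z)\,d\overline z\big).
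\end{align}
Let $\cW$ be the space of $\Qb$-valued functions on $\Q^3$ which are supported on a lattice and periodic modulo a sublattice. For $\omega\in\cW$ the Kudla--Millson theta function is the closed $1$-form
\begin{align*}
\Theta_\omega(\tau,z)\coloneqq\sqrt v\sum_\lambda\omega(\lambda)\,e^{-4\pi v\lambda_z^2}\,q^{\delta(\lambda)}\,d\lambda_z .
\end{align*}
Its $dz$ and $d\overline z$ components are Shintani's kernels \cite{Shi}. In $\tau$ it has weight $\frac32$ and satisfies $\Theta_\omega|\gamma=\Theta_{\omega_\gamma}$ for $\gamma\in\widetilde\Gamma$, where $\omega\mapsto\omega_\gamma$ is the Weil representation on $\cW$. In $z$ it descends to the open modular curve $Y$ of any congruence subgroup fixing $\omega$.

\subsection{Cycle integrals}
For $C\in H_1(Y,\R)$ put $g_{\omega,C}\coloneqq\int_C\Theta_\omega$.

\begin{lemma}\label{Lemma: cycles}
If $C\in H_1(Y,\Z)$, then $g_{\omega,C}$ is an algebraic element of $\cS$. The forms $g_{\omega,C}(t\tau)$ with $C$ a loop around a cusp span $\cU$.
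\end{lemma}

\begin{proof}
Represent $C$ by a path from a generic point $z_0$ to an equivalent point $z_1$. The form $\sqrt v\,e^{-4\pi v\lambda_z^2}d\lambda_z$ has the primitive
\begin{align*}
\tfrac14\sgn(\lambda_z)-\tfrac14\sgn(\lambda_z)\operatorname{erfc}\big(\sqrt{4\pi v}\,|\lambda_z|\big).
\end{align*}
For fixed $\delta(\lambda)$, the weighted sum of the second terms converges absolutely and is the same at $z_0$ and $z_1$. If $\delta(\lambda)\leq0$, then $\sgn(\lambda_z)$ is constant. Hence
\begin{align*}
g_{\omega,C}=\frac14\sum_{\delta(\lambda)>0}\omega(\lambda)\big(\sgn(\lambda_{z_1})-\sgn(\lambda_{z_0})\big)q^{\delta(\lambda)},
\end{align*}
and each coefficient is a finite sum. The same holds for every $\omega_\gamma$, which proves the first claim.

For the second, we may move the cusp to $\infty$ by changing $\omega$. Take $z_1=z_0+M$ and let $\operatorname{Im}z_0\to\infty$. Only forms with $a=0$ remain, and we obtain $\frac M2\sum_bb\,\psi(b)q^{b^2}$, where $\psi(b)$ is the sum of $\omega(0,b,c)$ per unit length of $c$. Every algebraic-valued $\psi$ occurs.
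\end{proof}

\subsection{The Fourier expansion}
For $h\in\cM^!$ define the $1$-form $\alpha_{h,\omega}\coloneqq\pi(h,\Theta_\omega)$. Its $dz$ component is the Shimura lift of $h$, as constructed by Niwa \cite{Niw} and Borcherds \cite[Theorem 14.3]{Bor}. We give the computation, since the power of $\pi$ matters.

\begin{proposition}\label{Prop: lift}
We have $\alpha_{h,\omega}=\eta_1+\overline{\eta_2}$, where $\eta_1,\eta_2$ are meromorphic differentials with at most simple poles, at cusps and CM points. Loops around CM points have period zero, and
\begin{align}\label{Eqn: period}
\int_C\alpha_{h,\omega}=\pi(h,g_{\omega,C})\qquad(C\in H_1(Y,\R)).
\end{align}
If $h$ is algebraic, then $\alpha_{h,\omega}$ is admissible on the complement of the poles.
\end{proposition}

\begin{proof}
The integral over $\cF_1$ is real-analytic in $z$. Put $A(\lambda)\coloneqq\Av_\gamma c_{h|\gamma}(\delta(\lambda))\overline{\omega_\gamma(\lambda)}$. By \eqref{Eqn: lambda}, the region $v\geq1$ contributes
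\begin{align*}
\frac i8\sum_{\lambda\neq0}A(\lambda)\,e^{-4\pi|\lambda(z)|^2/y^2}\Big(\frac{dz}{\lambda(z)}-\frac{d\overline z}{\lambda(\overline z)}\Big).
\end{align*}
So $\alpha_{h,\omega}$ is real-analytic except at the roots $z_\lambda\in\HH$ of finitely many classes of forms with $\delta(\lambda)<0$. Each such $\lambda$ contributes the singularity
\begin{align}\label{Eqn: singularity}
\frac{\sgn(a)A(\lambda)}{8\sqrt{|\delta(\lambda)|}}\;d\log|z-z_\lambda|^2,
\end{align}
which has no period around $z_\lambda$. Away from these points the limit in $T$ is locally uniform, and \eqref{Eqn: period} follows.

Next we apply Poisson summation in $c$. Define the bijection $\omega\mapsto\widehat\omega$ of $\cW$ by requiring $\sum_c\omega(a,b,c)\phi(c)=\sum_d\widehat\omega(a,b,d)\int_\R\phi(c)e(cd)\,dc$ for all Schwartz functions $\phi$. With $\beta\coloneqq b+2ax$ and $\zeta\coloneqq d-4a\tau$, a Gaussian integral shows that the coefficient of $d\overline z$ in $\Theta_\omega$ is $\sum_{a,d}\theta_{\omega;a,d}$, where
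\begin{align*}
\theta_{\omega;a,d}\coloneqq\frac14\sum_b\widehat\omega(a,b,d)\Big(\frac{y\overline\zeta}{4v}+\beta\Big)e^{-\pi y^2|\zeta|^2/4v}\,e\big(\beta^2\tau-d\cdot(ax^2+bx)\big).
\end{align*}
In this model $\gamma\in\widetilde\Gamma$ acts on the row vector $(-4a,d)$ by right multiplication, and on $b$ through the Weil representation of the form $b^2$. Moreover, $\theta_{\omega;a,d}|\gamma=\theta_{\omega_\gamma;a',d'}$ with $(-4a',d')=(-4a,d)\gamma$ \cite[Theorems 4.1 and 5.2]{Bor}.

The term $(a,d)=(0,0)$ does not depend on $z$. For large $y$ the Gaussian dominates the growth of $h$ near the real line, so the other terms can be unfolded to those with $a=0$ and $d>0$. Put $B(b,d)\coloneqq\Av_\gamma c_{h|\gamma}(b^2)\overline{\widehat{\omega_\gamma}(0,b,d)}$. These terms contribute
\begin{align*}
\frac\pi2\lim_{T\to\infty}\int_0^T\sum_{d>0}\sum_bB(b,d)\,e(bdx)\Big(\frac{yd}{4v}+b\Big)e^{-\pi y^2d^2/4v-4\pi b^2v}\,\frac{dv}{\sqrt v}
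\end{align*}
to the coefficient of $dz$ in $\alpha_{h,\omega}$. For $b\neq0$ the integral over $v$ equals $\frac12(1+\sgn b)e^{-2\pi|b|dy}$. The substitution $v\mapsto y^2v$ shows that the terms with $b=0$ contribute a constant. Therefore the $dz$ component is
\begin{align}\label{Eqn: Fourier}
\eta_1=\Big(c_0+\frac\pi2\sum_{b,d>0}B(b,d)\,e(bd\,z)\Big)dz .
\end{align}
By analytic continuation and \eqref{Eqn: singularity}, $\eta_1$ is meromorphic on $\HH$ with simple poles. Its expansions at other cusps are of the same shape, with a different $\omega$.

Let $h$ be algebraic. Since $2\pi i\,dz=d\log e(z)$, all non-constant coefficients in the expansion of $\eta_1$ at $\infty$ are algebraic. For $\sigma\in\operatorname{Aut}(\C/\Qb)$, the difference $\eta_1^\sigma-\eta_1$ is then a constant multiple of $dz$ on a modular curve, hence zero. So $\eta_1$ is defined over $\Qb$.

Finally, let $\iota(z)\coloneqq-\overline z$ and $\omega^*(a,b,c)\coloneqq\omega(a,-b,c)$. Then $\alpha_{h,\omega}=\iota^*\alpha_{h,\omega^*}$, which gives the same conclusions for $\eta_2$.
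\end{proof}

\begin{proposition}\label{Prop: span}
Every algebraic $g\in\cS$ is a finite sum of forms $g_{\omega,C}(t\tau)$ with $\omega\in\cW$, $C$ integral and $t\in\Q_{>0}$.
\end{proposition}

\begin{proof}
These sums form a $\Qb$-vector space $\mathcal G$ of algebraic cusp forms. The span of the $g_{\omega,C}$ is stable under $\widetilde\Gamma$ and under rational translations. Every element of $\mathrm{GL}_2^+(\Q)$ is the product of an element of $\SL_2(\Z)$ and an upper triangular matrix, so $\mathcal G$ is stable under $\widetilde\Gamma$. By averaging down to a given level, it thus suffices to show that any $h\in\cS$ orthogonal to $\mathcal G$ is zero.

Suppose not. By \eqref{Eqn: dilation} we may assume that $c_h(1)\neq0$. Since $h$ is cuspidal, $\alpha_{h,\omega}$ has no poles in $\HH$ and $B(0,d)=0$. The constant $c_0$ then comes from $(a,d)=(0,0)$ alone, and changes sign under $\omega\mapsto\omega^*$. So the constant term of $\alpha_{h,\omega}$ is $2c_0\,dx$. All periods vanish by \eqref{Eqn: period}, whence $c_0=0$ at every cusp. Thus $\alpha_{h,\omega}$ is an exact harmonic form on a compact curve, and it is zero for every $\omega$.

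Let $h$ have level $\Gamma(M)$ with $4\mid M$. Let $\widehat\omega$ be the characteristic function of the set given by $b\in\Z$ and $(-4a,d)\in(0,1)+M\Z^2$. Only $\gamma$ lying over $\Gamma_0(M)$ contribute to $B(b,d)$, and these multiply the characteristic function of $b\in\Z$ by the theta multiplier. Hence $B$ is supported on $\Z^2$. Only $\gamma$ lying over $\Gamma_1(M)$ contribute to $B(1,1)$, and each contributes $c_h(1)$. So the coefficient of $e(z)$ in \eqref{Eqn: Fourier} is non-zero, a contradiction.
\end{proof}

\subsection{Inner products as periods}

\begin{proof}[Proof of Theorem \ref{Thm: periods}]
Write $g_i=\sum_jg_{\omega_{ij},C_{ij}}(t_{ij}\tau)$ by Proposition \ref{Prop: span}. By \eqref{Eqn: dilation} and Proposition \ref{Prop: lift}, $\Omega$ is the integral of an admissible form over the cycle $\sum C_{ij}$ on a disjoint union of punctured modular curves. Using $\iota$ on the antiholomorphic part, we obtain $\Omega\in\cP$. If all $g_i\in\cU$, then by Lemma \ref{Lemma: cycles} we may take the $C_{ij}$ to be loops around cusps. The residue theorem gives $\Omega\in\Qb\pi$.

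Now let all $g_i\in\cU^\perp$. Define $g_i^\flat$ by replacing each $C_{ij}$ with $C_{ij}^\flat$, formed on the open modular curve. By Lemma \ref{Lemma: cycles} we have $g_i^\flat=g_i+\vartheta_i$ with $\vartheta_i\in\cU$. The operation $\flat$ commutes with filling in CM points, and loops around these have period zero. So Lemma \ref{Lemma: transcendence} (1) shows that, for all algebraic $h_1',\dots,h_k'\in\cM^!$,
\begin{align}\label{Eqn: flat}
\pi\sum_i(h_i',g_i)\in\cL\quad\Longrightarrow\quad\sum_i(h_i',g_i+\vartheta_i)=0.
\end{align}
Take one $h_i'$ to be any algebraic element of $\cU$ and the others to be zero. Then $(h_i',g_i)=0\in\cL$, so $(h_i',\vartheta_i)=0$. Hence $\vartheta_i=0$ for all $i$. Now \eqref{Eqn: flat} with $h_i'=h_i$ is the last claim.
\end{proof}

\section{Evaluating the Green function at special points}\label{Sec: values}

\subsection{The value as an inner product}
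The following is a version, for arbitrary $L$ and both parities of $s$, of the evaluation of higher Siegel theta lifts in \cite{BEY,Mal,HIPS}.

\begin{proposition}\label{Prop: value}
Let $w$ be a special point and $h\coloneqq H_s(f)\in M^!_{3/2,N^-}$. Then $h$ is algebraic and
\begin{align*}
G_f(w)=\frac\pi2(h,\Theta_{N^-})+\pi\kappa,
\end{align*}
where $\kappa\in\Qb$ depends only on $s$ and on $Q(X)$ and $c_f(X,-Q(X))$ for $X\in L'\cap w$.
\end{proposition}

\begin{proof}
Algebraicity is clear from the definition of $H_s$. Put
\begin{align*}
A_m(y)\coloneqq\frac{m^s}{\Gamma(s)}\int_0^yt^{s-1}e^{-mt}dt,\qquad f_0\coloneqq\sum_{\mu}\sum_{m>0}c_f(\mu,-m)A_m(4\pi v)q^{-m}\e_\mu .
\end{align*}
Since $f$ has negative weight, it equals the Maass--Poincar\'e series $\frac14\sum_{\widetilde\Gamma_\infty\backslash\widetilde\Gamma}f_0|\gamma$ \cite[Section 1.3]{Bru}. Hence $h=\frac14\sum H_s(f_0)|\gamma$.

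As $v\to0$ we have $D^if_0\ll v^{s-i}$. So the $L^2$-norm of $H_s(f_0)$ over $0\leq u\leq1$ is $O(v^{s/2-1/4})$. That of $\Theta_{N^-}$ is $O(v^{-1-\epsilon})$, since its coefficients are $O(n^{1/2+\epsilon})$. As $s\geq2$, the function $\langle H_s(f_0),\overline{\Theta_{N^-}}\rangle v^{-1/2}$ is absolutely integrable near $v=0$, and we may unfold. Integration over $u$ gives
\begin{align*}
\int_{\cF_T}\langle h,\overline{\Theta_{N^-}}\rangle v^{\frac32}d\mu=\sum_{\substack{X\in L'\\Q(X)>0}}c_f(X,-Q(X))\,I_T(X)+o(1).
\end{align*}
Here, with $X_w$ the projection of $X$ to $w$, $m=Q(X)$, $r=r(X_w)$ and $n=r^2-m\geq0$,
\begin{align*}
I_T(X)\coloneqq\frac1{\sqrt{4\pi}}\int_0^{4\pi T}\big(p_s(-m-\partial_y,r)A_m\big)(y)\,e^{-ny}\frac{dy}{\sqrt y}.
\end{align*}

Suppose that $n>0$. Then $I_T(X)\ll|r|^{-s-1}$ uniformly in $T$, and $O(R^{2+\epsilon})$ terms have $|r|\leq R$. So we may let $T\to\infty$ termwise. The function $A_m$ vanishes to order $s$ at $0$ and has Laplace transform $m^s\sigma^{-1}(\sigma+m)^{-s}$. Inserting $y^{-1/2}=\pi^{-1/2}\int_\R e^{-t^2y}dt$, we obtain for $r>0$
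\begin{align*}
I_\infty(X)&=\frac{m^s}{2\pi}\int_\R\frac{(r+it)^s+(r-it)^s}{(n+t^2)(r^2+t^2)^s}\,dt=\frac{m^s}{\pi}\int_\R\frac{dt}{(n+t^2)(r-it)^s}\\
&=\frac{m^s}{\sqrt n\,(r+\sqrt n)^s}=m^{\frac{s-1}2}\varphi_s\Big(\frac r{\sqrt m}\Big).
\end{align*}
We have $r/\sqrt m=\cosh d(w,\R X)$. Under $X\mapsto-X$, both $I_\infty$ and $c_f$ are multiplied by $(-1)^s$. So these terms add up to $\frac2\pi G_f(w)$.

The finitely many terms with $n=0$ are those with $X\in w$. There $p_s(-m-\partial_y,r)A_m$ is a constant plus $e^{-my}$ times a polynomial with algebraic coefficients. Thus $I_T(X)$ is a multiple of $\sqrt T$, plus an algebraic number, plus $o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm: main}]
Let $k\in\mathbf H(\A_f)$. The value $G_f(w_k)$ is obtained from \eqref{Eqn: Green} at $z=w$ by replacing each coset $L+\mu$ with $k(L+\mu)$. Since $k$ fixes $w$ pointwise, this changes neither $h$ nor $\kappa$ in Proposition \ref{Prop: value}, and it replaces $\Theta_{N^-}$ with $\Theta_k$. Averaging over $k$ and using \eqref{Eqn: decomposition}, we find that
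\begin{align}\label{Eqn: difference}
G_f^{\spn}(w)=\frac\pi2(h,E)+\frac\pi2(h,\vartheta)+\pi\kappa,\qquad G_f(w)-G_f^{\spn}(w)=\frac\pi2(h,g).
\end{align}
The first number lies in $\cL$ by Lemma \ref{Lemma: Eisenstein} and Theorem \ref{Thm: periods}. By Theorem \ref{Thm: periods} the second lies in $\cP$, and it lies in $\cL$ only if it vanishes.
\end{proof}

\subsection{Eichler--Selberg type relations and equidistribution}\label{Sec: failure}
If all values at $w$ were logarithmic, a mock modular form with shadow $g$ would satisfy an Eichler--Selberg type relation with no correction term. We show that this forces $g_0=0$.

\begin{proof}[Proof of Theorem \ref{Thm: failure}]
(1) Suppose that $G_f(w)\in\cL$ for all algebraic $f$ of weight $1-s$. Let $F$ be a harmonic Maass form for $\rho_N$ with shadow $g$. By Theorem \ref{Thm: main}, together with \eqref{Eqn: difference}, \eqref{Eqn: Stokes} and \eqref{Eqn: adjoint}, we have $\CT\langle f,B_s(F^+)\rangle=0$ for all $f$. By Serre duality $B_s(F^+)$ is modular. Therefore $R\coloneqq F^+|\widetilde S-F^+=F^--F^-|\widetilde S$ satisfies $B_s(R)=0$.

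The function $F^-$ is the non-holomorphic Eichler integral of $g$. So, up to a non-zero constant,
\begin{align*}
R_\nu(\tau)=\int_0^\infty\frac{g_\nu(it)}{\sqrt{t-i\tau}}\,dt\ \sim\ \sum_{l\geq0}\binom{-1/2}{l}a_{\nu,l}\,(-i\tau)^{-\frac12-l}\qquad(u\to\infty),
\end{align*}
and this expansion may be differentiated termwise. Here $a_{\nu,l}=l!\sum_nc_g(\nu,n)(2\pi n)^{-l-1}$, which is non-zero for large $l$ if $g_\nu\neq0$.

For $x$ in the projection of $L$ to $w$, let $\nu(x)\in N'/N$ be the unique class with $x+\nu(x)\in L$. Assume that $g_0\neq0$, and take the least $l$ for which some $a_{\nu(x),l}$ is non-zero. In the equation $B_s(R)_0=0$, translate $\tau$ by large integers which fix every $q^{Q(x)}$. Derivatives of $R$ are of lower order, so the leading term gives
\begin{align*}
\sum_xa_{\nu(x),l}\,r(x)^sq^{Q(x)}=0.
\end{align*}
Since $s$ is even and $g_{-\nu}=g_\nu$, the terms $x$ and $-x$ are equal. So $a_{\nu(x),l}=0$ for all $x\neq0$, and also for $x=0$ because $\nu(x)$ is periodic. This is a contradiction, whence $g_0=0$.

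It follows that $N^-$ represents every integer represented by its spinor genus. Up to isometry and scaling, only finitely many positive ternary lattices have this property \cite{BEHH}. If the bilinear form on $N$ is divisible by $t$, then $t^2\mid\det L$, since $N$ is primitive of corank one. So $\det N$ is bounded, and so is the norm of a generator of $P$. Vectors of bounded positive norm fall into finitely many $\Gamma$-orbits.

(2) The spinor genus of $w$ is the image in $\Gamma\backslash\Gr(L)$ of an adelic orbit of $\mathbf H$. This group is simply connected and is a maximal connected subgroup of the simply connected group $\mathbf G$. By a theorem of Einsiedler, Margulis, Mohammadi, and Venkatesh \cite{EMMV}, such orbits equidistribute in $\mathbf G(\Q)\backslash\mathbf G(\A)$ as their volumes tend to infinity. Along our sequence $|\det N|\to\infty$, and the volumes tend to infinity by Siegel's mass formula. So the spinor genera equidistribute in $\Gamma\backslash\Gr(L)$.

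Off a discrete set, $G_f$ is a non-zero Laplace eigenfunction with non-zero eigenvalue. It is thus real-analytic and non-constant, and its distribution has no atoms. Hence the largest mass which a spinor genus gives to a level set of $G_f$ tends to $0$. By Theorem \ref{Thm: main} (3), the points of a spinor genus with value in $\cL$ lie in a single level set.
\end{proof}

\begin{proof}[Proof of \eqref{Eqn: example}]
In this example $G_f$ is positive. By equidistribution, $G_f^{\spn}(\sqrt m\,\mathrm j)$ is bounded below by a positive constant for large $m$. On the other hand, the orbit of $\mathrm j$ is uniformly discrete, its distance from $\sqrt m\,\mathrm j$ tends to infinity, and $\varphi_2(\cosh d)$ is integrable on hyperbolic space. So $G_f(\sqrt m\,\mathrm j)\to0$, and Theorem \ref{Thm: main} (3) applies.
\end{proof}

\section{Coefficients of mock modular forms}\label{Sec: mock}

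The group $\Mp_2(\A_f)$ acts on $\cU^\perp$. We need the following results of Waldspurger \cite{Wal80,Wal91}.
\begin{enumerate}
\item[(W1)] The space $\cU^\perp$ is a multiplicity-free sum of irreducible representations. If two of them agree at almost all primes, then at every prime they lie in the same local packet. For each non-trivial character of $\Q_p$, the twisted Jacquet modules of the members of a local packet have total dimension one. An unramified packet has one member.
\item[(W2)] If a constituent contains a form with non-zero coefficient of $q^1$, then it is the Shintani lift of a newform $\Phi$ of weight $2$ on some $\Gamma_0(M')$, with trivial character and $L(\Phi,1)\neq0$.
\end{enumerate}
Suppose that $\omega$ is fixed by the group $K_0(M')\subset\mathrm{GL}_2(\widehat\Z)$, and that $C$ lies in the $\Phi$-isotypic part $H_1^\Phi$ of $H_1(Y_0(M'),\R)$. By Poincar\'e duality, $g_{\omega,C}$ is a combination of Shintani lifts of $\Phi$ and $\overline\Phi$. So it lies in the constituent in (W2).

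\begin{proof}[Proof of Theorem \ref{Thm: BO}]
Put $g\coloneqq\xi_{1/2}F$, and say that $F$ is \emph{finite} if its coefficients $c_F^+(n)$ span a finite-dimensional $\Qb$-space.

Suppose that $g\in\cU$. By Theorem \ref{Thm: periods}, the numbers $(h,g)$ with $h$ algebraic span a finite-dimensional space. By Riemann--Roch, for each $n$ there is an algebraic $h$ on $\Gamma_1(M)$ whose polar part consists of $q^{-n}$ at $\infty$ and of terms of order bounded independently of $n$. Then \eqref{Eqn: Stokes} expresses $c_F^+(n)$ through $(h,g)$ and a fixed finite set of coefficients of $F$ at the cusps. So $F$ is finite.

Now suppose that $F$ is finite and $g\notin\cU$. We derive a contradiction in three steps.

\emph{Step 1: normalisation.} Finiteness is preserved by complex linear combinations, by the Hecke operators $T(p^2)$ with $p\nmid M$, and by rational translations and dilations. The systems of Hecke eigenvalues in $\cU$ are Eisenstein, and those in $\cU^\perp$ are cuspidal. After applying a polynomial in the $T(p^2)$, we may thus assume that $g$ is a non-zero eigenform in $\cU^\perp$. After a dilation we may assume that $c_g(1)\neq0$. The form $g$ is still an eigenvector of the diagonal matrices in $\SL_2(\widehat\Z)$.

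Choose a constituent in which the component of $g$ has non-zero first coefficient, and let $\Phi$ and $M'$ be as in (W2). Let $S$ be a finite set of primes which contains the divisors of $2M'$ and outside which $g$ is unramified. By Bump, Friedberg, and Hoffstein \cite{BFH}, there is an infinite set $\mathcal D$ of fundamental discriminants $\Delta<-4$ such that all primes of $S$ split in $\Q(\sqrt\Delta)$ and $L'(\Phi\otimes\chi_\Delta,1)\neq0$. Let $n_0$ be an accumulation point of $\mathcal D$ in $\prod_{p\in S}(\Z_p^\times)^2$. Choose $r\in\Z$ with $r^2\equiv n_0\pmod{4M'}$.

\emph{Step 2: comparison with cycle integrals.} Let $\omega_r$ be the characteristic function of the integral forms $[a,b,c]$ with $M'\mid a$ and $b\equiv r\pmod{2M'}$. It is fixed by $K_0(M')$. Let $\mathcal V\subset\cU^\perp$ be the space of forms which are unramified outside $S$ and have the same eigenvalues as $g$ there. It contains $g$, and it contains $g_{\omega_r,C}$ for all $C\in H_1^\Phi$.

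By (W1), the twisted Jacquet module of $\mathcal V$ at $S$, for the character with parameter $n_0$, has dimension at most one. A form has image zero in it if and only if its coefficients vanish on all integers $n\equiv n_0\pmod K$, for some modulus $K$ supported on $S$. For the parameter $1$ the image of $g$ is non-zero, because $c_g(1)\neq0$. The same holds for $n_0$, since $n_0$ is the square of a unit and $g$ is an eigenvector of the diagonal matrices.

We conclude that there is a multiple $K$ of $4M'$, supported on $S$, with the following property. Let $g_1$ be the part of $g$ with exponents $n\equiv n_0\pmod K$. Let $\omega$ be the odd part of the restriction of $\omega_r$ to forms with $\delta(\lambda)\equiv n_0\pmod K$. Since $\Theta_\omega$ only depends on the odd part of its weight function,
\begin{align}\label{Eqn: multiple}
g_{\omega,C}\in\C g_1\qquad\text{for all }C\in H_1^\Phi .
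\end{align}
The part $F_1$ of $F$ with exponents $n\equiv-n_0\pmod K$ is a finite harmonic Maass form with shadow $g_1$. We shrink $\mathcal D$ to its infinitely many elements $\Delta\equiv n_0\pmod K$.

\emph{Step 3: Heegner divisors.} Choose $M''$ such that $\Gamma_1(M'')$, acting with the theta multiplier, fixes $F_1$ and $\omega$. Consider the algebraic $h\in\cM^!$ on this group whose only polar terms are $q^\Delta$ at $\infty$, with $\Delta\in\mathcal D$. By Riemann--Roch their polar parts form an infinite-dimensional $\Qb$-space. By \eqref{Eqn: Stokes} and the finiteness of $F_1$, the numbers $(h,g_1)$ lie in a finite-dimensional one. So there is such an $h$ with non-zero polar part $\sum_\Delta\beta_\Delta q^\Delta$ and $(h,g_1)=0$.

Let $\alpha\coloneqq\alpha_{h,\omega}=\eta_1+\overline{\eta_2}$, a form on $Y_0(M')$. By \eqref{Eqn: period} and \eqref{Eqn: multiple}, its periods over $H_1^\Phi$ vanish. Let $\mathcal T$ be a polynomial in the Hecke operators $T_p$ with $p\nmid M'$, with real algebraic coefficients, which projects $H_1(Y_0(M'),\R)$ onto $H_1^\Phi$. Then $\mathcal T\alpha$ is admissible and exact. By Lemma \ref{Lemma: transcendence} (2), $\mathcal T$ annihilates the class of the residue divisor of $\eta_1$ in $J_0(M')(\Qb)\otimes_\Z\Qb$.

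Let $P_{\Delta,r}$ be the Heegner divisor of \cite{GKZ}, formed from the positive definite forms of discriminant $\Delta$ in the support of $\omega_r$. Put $Z_\Delta\coloneqq P_{\Delta,r}-P_{\Delta,-r}$. Since $h$ has poles only at $\infty$, the number $A(\lambda)$ in \eqref{Eqn: singularity} is a fixed positive multiple of $\beta_{\delta(\lambda)}\omega(\lambda)$. So the residue divisor of $\eta_1$ is a non-zero multiple of $\sum_\Delta\beta_\Delta|\Delta|^{-1/2}Z_\Delta$, plus a cuspidal divisor of degree zero. By the Manin--Drinfeld theorem,
\begin{align}\label{Eqn: relation}
\sum_\Delta\beta_\Delta|\Delta|^{-\frac12}\,\mathcal TZ_\Delta=0\qquad\text{in }J_0(M')(\Qb)\otimes_\Z\Qb .
\end{align}

The divisor $P_{\Delta,r}$ is defined over $\Q(\sqrt\Delta)$. Both complex conjugation and the Fricke involution send it to $P_{\Delta,-r}$. As $L(\Phi,1)\neq0$, the Fricke involution acts by $-1$ on the $\Phi$-isotypic part. So $\mathcal TZ_\Delta$ is twice the $\Phi$-component of the Heegner point $P_{\Delta,r}-\deg(P_{\Delta,r})\infty$. By the Gross--Zagier formula \cite{GZ}, its height is a non-zero multiple of $L(\Phi,1)L'(\Phi\otimes\chi_\Delta,1)$. Hence $\mathcal TZ_\Delta\neq0$.

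The absolute Galois group of $\Q$ acts on $\mathcal TZ_\Delta$ through $\chi_\Delta$, and these characters are distinct. So the classes $\mathcal TZ_\Delta$ are linearly independent, which contradicts \eqref{Eqn: relation}.
\end{proof}

\medskip
\noindent{\footnotesize The entry \cite{Sni} describes the result used, Snitz's twisted Siegel--Weil formula, and is not the title of his paper.}

\end{document}
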